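# Greenberg's μ = 0 conjecture holds for all but finitely many primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E/\mathbb Q$ be any elliptic curve. We prove that its analytic and algebraic cyclotomic $\mu$-invariants vanish at every sufficiently large ordinary prime, and that its signed $\mu$-invariants vanish at every sufficiently large supersingular prime. The proof is archimedean. At a level $p^n$ with $n\log p\asymp p^{0.79}$, the coefficients of the Mazur–Tate element are too small, and too often distinct, to be congruent modulo $p$.

## 1. Introduction

Let $E/\mathbb Q$ be an elliptic curve, $p$ an odd prime of good reduction, and $\mathbb Q_\infty$ the cyclotomic $\mathbb Z_p$-extension.

For ordinary $p$, let $L_p(E)$ be the $p$-adic $L$-function and $X(E)$ the Pontryagin dual of $\mathrm{Sel}_{p^\infty}(E/\mathbb Q_\infty)$. Greenberg conjectured that $\mu(X(E'))=0$ for some curve $E'$ isogenous to $E$, and hence that $\mu(X(E))=0$ whenever $E[p]$ is irreducible [Gr, Conjecture 1.11]. This is the analogue for elliptic curves of the Ferrero–Washington theorem. For supersingular $p$, the same vanishing is conjectured for Pollack's $L_p^\pm(E)$ and Kobayashi's $X^\pm(E)$ [Po, Ko].

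**Theorem 1.** *For every elliptic curve $E/\mathbb Q$ there is a constant $p_0(E)$ such that the following hold for every prime $p\ge p_0(E)$.*

*(a) If $p$ is ordinary, then $\mu(L_p(E))=\mu(X(E))=0$.*

*(b) If $p$ is supersingular, then $\mu(L_p^\pm(E))=\mu(X^\pm(E))=0$ for both signs.*

There is no hypothesis on the rank, the conductor or complex multiplication.

Let $G\subset\mathbb Z_p^\times$ be the group of $(p-1)$-th roots of unity. For ordinary $p$, each character $\chi:G\to\mathbb Z_p^\times$ gives a Teichmüller branch $L_p(E,\chi)$, and $L_p(E)$ is the trivial branch.

**Theorem 2.** *Let $p\ge p_0(E)$ be ordinary and let $k\mid p-1$. Then $\mu(L_p(E,\chi))=0$ for more than one tenth of the characters $\chi$ of order $k$.*

**Corollary 3.** *(a) For $p\ge p_0(E)$, the dual fine Selmer group of $E$ over $\mathbb Q_\infty$ is finitely generated over $\mathbb Z_p$. That is, Conjecture A of Coates and Sujatha [CS] holds.*

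*(b) For ordinary $p\ge p_0(E)$, every $p$-ordinary newform of weight at least $2$ with residual representation $E[p]$ has analytic and algebraic $\mu$-invariant zero.*

*(c) If $K$ is a quadratic or multiquadratic field, then the dual of $\mathrm{Sel}_{p^\infty}(E/K\mathbb Q_\infty)$ has $\mu=0$ for all but finitely many ordinary $p$.*

### Previous results

For reducible $E[p]$, Greenberg's conjecture was proved in part by Greenberg and Vatsal [GV], and for all odd ordinary $p$ in a recent preprint of Lin and Yin [LY]. This covers finitely many primes for each curve. The irreducible case is described in [LY] as seemingly out of reach. To our knowledge, the best general results in that case were the following.

* If $L(E,1)\ne0$, the value at the trivial character gives $\mu=0$ for large $p$ with $a_p\neq1$. This says nothing in positive rank.
* Kim and Sun [KS] proved, for suitable $p$, that $\mu=0$ on at least one unspecified branch. Kwon [Kw], whose paper was our starting point, extended this to Bianchi modular forms.
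* Chakravarthy [Ch] proved $\mu\le1$ for all but finitely many ordinary $p$.
* Gajek-Leonard [GL] proved $\mu^\pm\le1$ for all but finitely many supersingular $p$ with a prescribed value of $\lambda^\pm$.

We do not settle the conjecture at the primes below $p_0(E)$, and the constant given by the proof is enormous. We also do not treat Bianchi forms that are not base changes.

### Method

A coefficient of the Mazur–Tate element of level $q=p^n$ is a sum of $p-1$ modular symbols. If $\mu>0$, all these coefficients are congruent modulo $p$. Comparing such a divisibility with archimedean size is Chakravarthy's idea. His pointwise bound $O(p\log q)$ exceeds $p$, so it cannot give $\mu=0$.

We prove square-root cancellation in mean square once $\log q$ is as large as $p^{0.79}$. The tool is the sieve for Hecke eigenvalues of Holowinsky [Ho], applied on lattices as by Blomer and Michel [BM] and, for fixed $p$, in [BBMM]. The sieve saves only a power of $\log q$, but at our level this is a power of $p$.

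We must then exclude the possibility that the coefficients are constant apart from a few spikes of size $p$. We do this by correlating them with a test function whose fourth moment is small. The correlation is a first-moment calculation of the kind used in [LR, KS, Kw].

## 2. Reduction to an analytic theorem

Write $e(x)=e^{2\pi ix}$. Let $f=\sum a_me(mz)$ be the newform of level $N$ attached to $E$. Put
$$\lambda(m)=\frac{a_m}{\sqrt m},\qquad c_m=\frac{a_m}m,\qquad F(z)=\sum_{m\ge1}c_me(mz)=2\pi i\int_{i\infty}^zf(u)\,du .$$
The integral also defines $F(r)$ for $r\in\mathbb Q$. Since $F$ has period $1$, the value $F(x/p^n)$ makes sense for $x\in\mathbb Z_p$. For a character $\psi:G\to\mathbb C^\times$ and $a\in(\mathbb Z/p^n)^\times$, set
$$\theta_\psi(a)=\sum_{\eta\in G}\psi(\eta)F(a\eta/p^n).$$

Implied constants may depend on $E$, and $p$ is always sufficiently large in terms of $E$. We write $\mathbb E$ for the average over $a\in(\mathbb Z/p^n)^\times$.

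**Theorem 4.** *Suppose that $p^{0.79}\le n\log p\le2p^{0.79}$. Uniformly in $\psi$:*

*(i) $\mathbb E|\theta_\psi|^2\ll p^{1.79}\log p$.*

*(ii) For every $c\in\mathbb C$, the proportion of $a$ with $\theta_\psi(a)\neq c$ is $\gg p^{-0.007}$, uniformly in $c$.*

We first deduce the results of §1. Let $\Omega^+$ and $\Omega^-$ be the real and imaginary Néron periods. By the Manin–Drinfeld theorem there is an integer $D=D(E)\geq 1$ such that
$$[r]^\pm:=\frac{F(r)\pm F(-r)}{2\Omega^\pm}\in D^{-1}\mathbb Z\qquad(r\in\mathbb Q).$$
We assume $p\nmid DN$. For $\chi:G\to\mathbb Z_p^\times$ with $\chi(-1)=\pm1$, and $a\in\mathbb Z_p^\times$, put
$$\vartheta_{n,\chi}(a)=\sum_{\eta\in G}\chi(\eta)[a\eta/p^n]^\pm\in\mathbb Z_p .$$

**Proposition 5.** *Let $n$ be as in Theorem 4 and let $k\mid p-1$. Let $\beta$ be the proportion of characters $\chi$ of order $k$ for which $\vartheta_{n,\chi}$ is constant modulo $p$. Then $\beta<9/10$. In particular $\vartheta_{n,1}$ is not constant modulo $p$.*

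*Proof.* Fix a complex character $\psi$ of order $k$, with $\psi(-1)=\pm1$. Then
$$x(a):=D\theta_\psi(a)/\Omega^\pm=D\sum_\eta\psi(\eta)[a\eta/p^n]^\pm\in\mathbb Z[\mu_k].$$
The prime $p$ splits completely in $\mathbb Q(\mu_k)$. The primes above it correspond to the embeddings $\iota:\mathbb Q(\mu_k)\to\mathbb Q_p$, and $\iota\circ\psi$ runs once through the characters $\chi$ of order $k$. Hence each difference $x(a)-x(b)$ is divisible by $\beta\varphi(k)$ distinct primes of norm $p$. If the difference is nonzero, the arithmetic–geometric mean inequality gives
$$\frac1{\varphi(k)}\sum_{\sigma}|\sigma x(a)-\sigma x(b)|^2\ge p^{2\beta},$$
where $\sigma$ runs over the complex embeddings.

Average over $a$ and $b$. By Theorem 4(ii), a proportion $\gg p^{-0.007}$ of the differences are nonzero. Theorem 4(i) applies to each $\sigma x=D\theta_{\sigma\psi}/\Omega^\pm$. Thus $p^{2\beta-0.007}\ll p^{1.79}\log p$, so $2\beta<1.8$ for large $p$. ∎

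*Proof of Theorem 2.* Let $\alpha$ be the unit root of $X^2-a_pX+p$. By [MTT, §I.10], $L_p(E,\chi)$ is the $\mathbb Z_p$-valued measure on $1+p\mathbb Z_p$ that gives $a+p^n\mathbb Z_p$ the mass
$$\alpha^{-n}\big(\vartheta_{n,\chi}(a)-\alpha^{-1}\vartheta_{n-1,\chi}(a)\big)\qquad(n\ge1).$$
If its $\mu$-invariant is positive, all these masses are divisible by $p$. Since $\vartheta_{n,\chi}(a\eta)=\chi(\eta)^{-1}\vartheta_{n,\chi}(a)$, the same divisibility holds for all $a\in\mathbb Z_p^\times$. By induction $\vartheta_{n,\chi}(a)\equiv\alpha^{-n}\vartheta_{0,\chi}(a)\pmod p$, and $\vartheta_{0,\chi}$ is constant. Now apply Proposition 5. ∎

*Proof of Theorem 1.* The analytic part of (a) is the case $k=1$ of Theorem 2.

If $p\ge5$ is supersingular, then $a_p=0$. By [Po, Proposition 6.18], the Mazur–Tate element
$$\sum_{a\in(\mathbb Z/p^n)^\times/G}\vartheta_{n,1}(a)\,[a]\in\mathbb Z_p\big[(\mathbb Z/p^n)^\times/G\big]$$
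is a multiple of the image of $L_p^+(E)$ or of $L_p^-(E)$, according to the parity of $n$. The range in Theorem 4 contains integers $n$ of both parities. By Proposition 5, neither $L_p^+(E)$ nor $L_p^-(E)$ is divisible by $p$.

For large $p$, the modules $X(E)$ and $X^\pm(E)$ are torsion, and their characteristic ideals contain $L_p(E)$ and $L_p^\pm(E)$ respectively. Without complex multiplication this follows from [Ka, Theorem 17.4] and [Ko, Theorems 1.2, 1.3 and 4.1], since the $p$-adic Galois representation is surjective for large $p$ [Se]. With complex multiplication it is [Ru, Theorem 12.3] and [PR]. The algebraic statements follow. ∎

*Proof of Corollary 3.* The fine Selmer group is contained in the ordinary or signed Selmer group, which gives (a). For (b), enlarge $p_0(E)$ so that $E[p]$ is irreducible. It is also $p$-distinguished, so by [EPW, Theorem 1] the vanishing of either $\mu$-invariant passes from one ordinary form with this residual representation to all of them. For (c), the Selmer group over $K\mathbb Q_\infty$ is the direct sum of the Selmer groups over $\mathbb Q_\infty$ of finitely many fixed quadratic twists of $E$. ∎

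The rest of the paper proves Theorem 4.

## 3. Notation and standard facts

Put
$$q=p^n,\quad L=\log q\asymp p^{0.79},\quad \varepsilon=10^{-3},\quad y=Lp^{-2\varepsilon},\quad Y=e^y,\quad Z=\exp(Lp^{-\varepsilon}).$$
Thus $p=Y^{o(1)}$, $Y=Z^{o(1)}$ and $Z=q^{o(1)}$ as $p\to\infty$. We fix $\psi$ and write $\theta=\theta_\psi$. The letter $\ell$ denotes a prime and $\tau$ is the divisor function. We write $\mathbb E_0$ for the average over all $a\in\mathbb Z/q$, so that $\mathbb Eg\le2\mathbb E_0g$ for $g\ge0$.

**(F1)** The function $\lambda$ is real and multiplicative, and $|\lambda(m)|\le\tau(m)$. Also $|f(x+it)|\ll1/t$.

**(F2)** We have $\sum_{m\le X}\lambda(m)^2=C_fX+O(X^{3/5})$ with $C_f>0$ (Rankin–Selberg).

**(F3)** We have $\sum_{\ell\le z}|\lambda(\ell)|/\ell\le0.85\log\log z+O(1)$. Indeed, without complex multiplication the mean of $|\lambda(\ell)|$ is $8/(3\pi)<0.85$ by the Sato–Tate theorem [BGHT]. With complex multiplication it is $2/\pi$ by Hecke's equidistribution theorem.

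**(F4)** Let $w=\pm1$ be the Fricke eigenvalue of $f$. For a unit $a$ modulo $q$, define $a^*$ by $Naa^*\equiv-1\pmod q$. Then for $t>0$,
$$F\Big(\frac aq\Big)=F\Big(\frac aq+it\Big)-wF\Big(\frac{a^*}q+\frac i{Nq^2t}\Big).$$
To see this, write $bq-Naa^*=1$. The matrix $\left(\begin{smallmatrix}b&a\\Na^*&q\end{smallmatrix}\right)\left(\begin{smallmatrix}0&-1\\N&0\end{smallmatrix}\right)$ multiplies $f(z)\,dz$ by $w$. It sends $\infty$ to $a/q$ and $a^*/q+i/(Nq^2t)$ to $a/q+it$.

**(F5)** Let $\mathcal L\subset\mathbb Z^2$ be a lattice of index $\Delta$. Its points with $|m|\le M$ and $|m'|\le M'$ either lie on one line through the origin or number $O(MM'/\Delta)$. This follows by triangulating their convex hull.

## 4. Diophantine properties of $G$

We cannot exclude that some elements of $G$ are congruent modulo $q$ to algebraic numbers of small height. This section limits how often that happens.

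Let $h$ be the absolute logarithmic Weil height. We use Liouville's inequality: if $u\in\overline{\mathbb Q}_p$ is nonzero and algebraic of degree at most $d$, then $|u|_p\ge e^{-dh(u)}$. Note that distinct elements of $G$ are at $p$-adic distance $1$.

**Lemma 6.** *Fix $A\ge1$, and let $K\subset\overline{\mathbb Q}_p$ be a number field of degree at most $A$. There are $O_A(\log p)$ elements $\eta\in G$ for which some $u\in K$ satisfies $h(u)\le A\log p$ and $|u-\eta|_p\le q^{-1/A}$.*

*Proof.* Take two such pairs $(u_1,\eta_1)$ and $(u_2,\eta_2)$. By pigeonhole there are integers $(i,j)\ne(0,0)$ with $|i|,|j|\le\sqrt p$ and $\eta_1^i\eta_2^j=1$. The number $u_1^iu_2^j-1$ has $p$-adic absolute value at most $q^{-1/A}$ and height $O_A(\sqrt p\log p)=o(L)$. By Liouville's inequality it is zero.

So the numbers $u$ generate a group of rank at most one. Each has the form $\zeta u_0^k$, with $u_0\in K$ fixed and $\zeta$ one of the $O_A(1)$ roots of unity in $K$. If $u_0$ is not a root of unity, then $h(u_0)\gg_A1$ by Northcott's theorem, so $|k|\ll_A\log p$. Finally, $u$ determines $\eta$. ∎

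**Lemma 7.** *Let $\xi\in G$. There are $O(p^\varepsilon)$ elements $\eta\in G$ that satisfy a congruence*
$$\gamma\eta\equiv\alpha+\beta\xi\pmod q$$
*with integers $|\alpha|,|\beta|,|\gamma|\le p^{100}$ and $\gamma\ne0$.*

*Proof.* For each such $\eta$ choose one congruence and put $l_\eta(X)=(\alpha+\beta X)/\gamma$. Then $|l_\eta(\xi)-\eta|_p\le p^{100}/q$, and in particular $l_\eta\ne0$.

Group together those $\eta$ whose polynomials are proportional. If $l_\eta=rl_{\eta'}$, then $h(r)\ll\log p$ and $|r-\eta/\eta'|_p\le p^{100}/q$. By Lemma 6, each class has $O(\log p)$ members. Choose one representative from each class of nonconstant polynomials, and let $k$ be the number of representatives. Put $d=1001$. If $\binom kd<p$, the total count is $O(p^{1/d}\log p)=O(p^\varepsilon)$.

Otherwise two different $d$-element sets $I,J$ of representatives have the same product in $G$. By unique factorization, $\prod_Il_\eta-\prod_Jl_\eta\neq0$. Clearing denominators gives a nonzero $Q\in\mathbb Z[X]$ of degree at most $d$, with coefficients of size $p^{O(1)}$, such that $|Q(\xi)|_p\le p^{100}/q$. Hence $Q$ is nonconstant and has a root $\xi_0\in\overline{\mathbb Q}_p$ with
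$$|\xi-\xi_0|_p\le p^{O(1)}q^{-1/d},\qquad h(\xi_0)\ll\log p .$$
Every $\eta$ being counted is then within $p^{O(1)}q^{-1/d}$ of $l_\eta(\xi_0)\in\mathbb Q(\xi_0)$, which has height $O(\log p)$. By Lemma 6 the total count is $O(\log p)$. ∎

Say that $r\in\mathbb Q^\times$ *represents* $\eta\in G$ if $|r-\eta|_p\le q^{-1/2}$. This relation respects products and inverses, and $r$ represents at most one $\eta$. Let $\mathcal R\subset\mathbb Q^\times$ be the group generated by all $r$ with $h(r)\le\log Z$ that represent an element of $G$.

**Lemma 8.** *There is a set $S$ of fewer than $2000$ primes, all at most $Z$ and different from $p$, with the following property. If $r\in\mathcal R$ and $v_\ell(r)=0$ for all $\ell\in S$, then $r=\pm1$.*

*Proof.* Take any $2000$ of the generators. By pigeonhole, some product of their powers represents $1$, with exponents not all zero and of absolute value at most $p^{1/2000}=p^{\varepsilon/2}$. This product has height $O(Lp^{-\varepsilon/2})=o(L)$, so it equals $1$ by Liouville's inequality. Thus $\mathcal R$ has rank less than $2000$. The valuations at the primes occurring in the generators span the dual of $\mathcal R\otimes\mathbb Q$. Choose a basis from among them. ∎

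Fix such a set $S$ and put $P=\prod_{\ell\in S}\ell$. All estimates below are uniform in $S$.

## 5. The second moment: proof of Theorem 4(i)

Take $t=1/(\sqrt Nq)$ and put $\Theta_\psi(a)=\sum_\eta\psi(\eta)F(a\eta/q+it)$. By (F4),
$$\theta(a)=\Theta_\psi(a)-w\Theta_{\bar\psi}(a^*).$$
Put $\gamma_m=|c_m|e^{-2\pi mt}$ and
$$\mathcal L_\eta=\{(m,m')\in\mathbb Z^2:m'\equiv\eta m \bmod q\},\qquad R(\eta)=\sum_{\substack{(m,m')\in\mathcal L_\eta\\m,m'\ge1}}\gamma_m\gamma_{m'} .$$
The map $a\mapsto a^*$ permutes the units. Passing from $\mathbb E$ to $\mathbb E_0$ and using orthogonality, we get
$$\mathbb E|\theta|^2\ll p\sum_{\eta\in G}R(\eta).\tag{1}$$

We have $\sum_{m\equiv x\ (q)}e^{-2\pi mt}\ll1$ for each $x$. So Cauchy–Schwarz and (F2) give
$$R(\eta)\le\sum_{x\bmod q}\Big(\sum_{m\equiv x}\gamma_m\Big)^2\ll\sum_mc_m^2e^{-2\pi mt}\ll L.\tag{2}$$

Call $\eta$ *exceptional* if $\mathcal L_\eta$ contains a nonzero vector with both coordinates at most $p^{100}$ in absolute value. By Lemma 6 with $K=\mathbb Q$, there are $O(\log p)$ exceptional $\eta$.

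**Proposition 9.** *If $\eta$ is not exceptional, then $R(\eta)\ll L^{-0.27}$.*

Since $L^{1.27}\ge p$, this proposition together with (1) and (2) gives
$$\mathbb E|\theta|^2\ll p\,(L\log p+pL^{-0.27})\ll pL\log p,\tag{3}$$
which is Theorem 4(i).

*Proof of Proposition 9.*

**Step 1: discarding sparse sets.** By the argument for (2), the pairs with $\max(m,m')>qL$ contribute an amount exponentially small in $L$. Cover the other pairs by $O(L^2)$ boxes $(M/2,M]\times(M'/2,M']$, where $M,M'\le2qL$ are powers of $2$. Put $X=\sqrt{MM'}$.

In a box, each $m$ is paired with $O(L)$ values of $m'$, and conversely. Recall that $\sum_{m\le M}\tau(m)^4\ll ML^{15}$. By Hölder's inequality, any set $\mathcal N$ of lattice points in the box contributes to $R(\eta)$ at most
$$\ll X^{-1}|\mathcal N|^{1/2}\Big(\sum_{\mathcal N}\tau(m)^4\Big)^{1/4}\Big(\sum_{\mathcal N}\tau(m')^4\Big)^{1/4}\ll L^8\,(|\mathcal N|/X)^{1/2}.$$
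We may therefore discard $O(XL^{-22})$ points from each box, at a total cost of $O(L^{-1})$.

The lattice points of a box that lie on one line through the origin are multiples of a vector $(u,v)\in\mathcal L_\eta$ with $u,v\ge1$. Since $\eta$ is not exceptional, $uv>p^{100}$. There are at most $\min(M/u,M'/v)\le Xp^{-50}$ such points, so they may be discarded. By (F5), we may then discard every box with $X\le qL^{-22}$.

We claim that for each remaining box, after further permitted discards,
$$\sum|\lambda(m)\lambda(m')|\ll\frac{X^2}qL^{-0.27}.\tag{4}$$
This proves the proposition, because $\gamma_m\gamma_{m'}\ll X^{-1}e^{-\pi(M+M')t}|\lambda(m)\lambda(m')|$ and
$$\sum_{M,M'}\frac{\sqrt{MM'}}q\,e^{-\pi(M+M')t}\ll1.$$

**Step 2: cutting the box into lines.** Let $(u,v)$ be a shortest nonzero vector of $\mathcal L_\eta$ for the norm $\max(|m|/M,|m'|/M')$, and let $\sigma$ be its norm. Minkowski's theorem gives $\sigma\le\sqrt q/X\le q^{-1/3}$. In particular $|u|,|v|<q$, which forces $uv\ne0$.

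Complete $(u,v)$ to a basis with $(u',v')$. Both coordinate projections of $\mathcal L_\eta$ are onto $\mathbb Z$, so $\gcd(u,u')=\gcd(v,v')=1$. Write the lattice points as
$$(m,m')=(ux+u'k,\ vx+v'k),\qquad x,k\in\mathbb Z.$$
We have $|k|q=|um'-vm|$. Hence the points of the box satisfy $|k|\le K:=2\sigma X^2/q$. For each $k$, the variable $x$ lies in an interval of length $H:=1/\sigma\ge q^{1/3}$. Note that $KH=2X^2/q$. Discard the line $k=0$.

Fix $k\neq0$. Put $g=\gcd(u,k)$, $g'=\gcd(v,k)$ and $Q=2p|uvk|\le q^3$. Then $m=g\,l(x)$ and $m'=g'l'(x)$, where $l,l'\in\mathbb Z[x]$ are primitive linear polynomials. Modulo any prime $\ell\nmid Q$, each of them has exactly one root, and the two roots are distinct.

Let $\lambda^*$ be the multiplicative function with $\lambda^*(\ell^e)=|\lambda(\ell^e)|$ for $\ell\nmid Q$ and $\lambda^*(\ell^e)=e+1$ for $\ell\mid Q$. Put $s=(\log L)/100$ and $z=q^{1/s}$. Let $j$ and $j'$ be the largest divisors of $l(x)$ and $l'(x)$ composed of primes $\le z$. Each of $m,m'\le q^2$ has at most $2s$ prime factors greater than $z$, counted with multiplicity. Since $2^{4s}\le L^{0.028}$, we obtain
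$$|\lambda(m)\lambda(m')|\le L^{0.028}\,\tau(g)\tau(g')\,\lambda^*(j)\lambda^*(j').\tag{5}$$

**Step 3: large $j$ or $j'$.** If $j>q^{1/20}$, then $l(x)$ has a divisor $j_0\in(q^{1/20},zq^{1/20}]$ composed of primes $\le z$. Since $l$ is primitive, each such $j_0$ divides $l(x)$ for $O(H/j_0)$ values of $x$. Put $\delta=48000/\log z$. By Rankin's trick, the number of these $x$ is
$$\ll Hq^{-\delta/20}\prod_{\ell\le z}(1-\ell^{\delta-1})^{-1}\ll HL^{-24}\log z\ll HL^{-23}.$$
The same bound holds for $j'$. Summing over $k$ gives $O(X^2q^{-1}L^{-23})=O(XL^{-22})$ points, which we discard.

**Step 4: the sieve.** Fix $j,j'\le q^{1/20}$. The corresponding $x$ lie in at most one residue class modulo $[j,j']$. They also avoid two classes modulo each prime $\ell\le z$ with $\ell\nmid jj'Q$. Since $H/[j,j']\ge q^{1/5}\ge z$, the upper bound sieve [HR, Theorem 2.2] shows that their number is
$$\ll\frac H{[j,j']}\prod_{\substack{\ell\le z\\\ell\nmid jj'Q}}\Big(1-\frac2\ell\Big)\ll\frac H{[j,j']}\,\frac{(\log L)^2}{(\log z)^2}.$$
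Here and below we use $\prod_{\ell\mid d}(1+1/\ell)\ll\log L$ for $1\le d\le q^4$.

A prime dividing both $j$ and $j'$ must divide $Q$. Summing over the pairs $(j,j')$ that occur and using (F3), we get
$$\sum_{j,j'}\frac{\lambda^*(j)\lambda^*(j')}{[j,j']}\le\prod_{\ell\mid Q}\Big(1+O\Big(\frac1\ell\Big)\Big)\prod_{\ell\le z}\Big(1+\frac{2|\lambda(\ell)|}\ell+O\Big(\frac1{\ell^2}\Big)\Big)\ll(\log L)^{O(1)}(\log z)^{1.7}.$$
By (5), the line indexed by $k$ contributes $\ll\tau(g)\tau(g')HL^{-0.272}(\log L)^{O(1)}$ to the sum in (4). Finally,
$$\sum_{0<|k|\le K}\tau(g)\tau(g')\le2K\sum_{d\mid uv}\frac{\tau(d)^2}d\ll K(\log L)^{O(1)}.$$
Since $KH=2X^2/q$, this proves (4). ∎

## 6. A test function with small fourth moment

### 6.1 A trigonometric polynomial

Fix a smooth function $\Phi:\mathbb R\to[0,1]$ supported in $[1,2]$ and equal to $1$ on $[4/3,5/3]$. Let $M$ run over the powers of $8$ in $[Y,Y^2/2]$. There are $\asymp y$ of them. Put
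$$W_M(x)=\sum_{(m,pP)=1}c_m\Phi(m/M)e(mx),\qquad W(x)=\sum_MW_M(x)=\sum_mb_me(mx).$$
The coefficients $b_m$ are real and supported on $Y\le m\le Y^2$ with $(m,pP)=1$. They satisfy $|b_m|\le|c_m|$, so $\sum b_m^2\ll y$.

**Lemma 10.** *We have $\|W_M\|_\infty\ll1$ and $\sum_mb_mc_m\gg y$.*

*Proof.* Write $\Phi(u)e^{2\pi u}/u=\int\Psi(\xi)e(u\xi)\,d\xi$ with $\Psi$ a Schwartz function. By (F1),
$$\sum_mc_m\Phi(m/M)e(mx)=\frac1M\int\Psi(\xi)f\Big(x+\frac{\xi+i}M\Big)d\xi\ll1.$$
Restricting to the multiples of an integer $d$ amounts to averaging over translates by $\frac1d\mathbb Z/\mathbb Z$. By inclusion–exclusion, the condition $(m,pP)=1$ therefore costs a factor of at most $2^{|S|+1}$.

For the second claim, put $A_\ell(X)=\sum_{e\ge0}\lambda(\ell^e)^2X^e$. If $\ell\mid N$, then $A_\ell^{-1}=1-\lambda(\ell)^2X$. Otherwise
$$A_\ell^{-1}=\frac{(1-\alpha_\ell^2X)(1-X)(1-\bar\alpha_\ell^2X)}{1+X},\qquad|\alpha_\ell|=1.$$
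In both cases the coefficients of $A_\ell^{-1}$ have absolute value at most $8$. Also $1\le A_\ell(1/\ell)\le\sum_e(e+1)^22^{-e}=12$. Convolving (F2) with these boundedly many factors gives
$$\sum_{\substack{m\le X\\(m,pP)=1}}\lambda(m)^2=C_fX\prod_{\ell\mid pP}A_\ell(1/\ell)^{-1}+O(X^{3/5}),$$
where the product is $\gg1$. So each $M$ contributes $\gg1$ to $\sum b_mc_m$. ∎

### 6.2 Clusters

Call distinct elements $\eta,\eta'\in G$ *adjacent* if $\eta/\eta'$ is represented by a rational number $r$ with $h(r)\le7y$. We apply the standard ball-growing procedure to this graph.

Choose a vertex, and let $B_i$ be the ball of radius $i$ about it in the current graph. Take the least $i$ with $|B_{i+1}|\le2|B_i|$. Then $i\le\log_2p$. Declare $B_i$ to be a *cluster*, delete $B_{i+1}$, and repeat until no vertices remain.

The clusters are disjoint, no edge joins two different clusters, and their union $\mathcal A$ has at least $(p-1)/2$ elements.

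Let $C$ be a cluster with centre $\eta_C$, and let $\eta\in C$. Multiplying along a path shows that $\eta/\eta_C$ is represented by some $r_\eta$ with $h(r_\eta)\le7y\log_2p\le\log Z$. Thus $r_\eta\in\mathcal R$. By Lemma 8, the vector $(v_\ell(r_\eta))_{\ell\in S}$ determines $\eta\in C$ up to sign.

Our test function is
$$T(a)=\sum_{\eta\in\mathcal A}\psi(\eta)W(a\eta/q).$$

**Proposition 11.** $\mathbb E_0|T|^4\ll p^{2+2\varepsilon}y^2$.

### 6.3 Proof of Proposition 11

In this subsection norms are taken with respect to $\mathbb E_0$. We use the following inequality three times. It is a form of Pisier's inequality for $4$-orthogonal sums [Pi].

**Lemma 12.** *There is an absolute constant $C_0$ such that, for any real functions $g_1,\dots,g_k$,*
$$\Big\|\sum_ig_i\Big\|_4^4\le2\Big|\sum_{i_1,\dots,i_4\text{ distinct}}\mathbb E_0\,g_{i_1}g_{i_2}g_{i_3}g_{i_4}\Big|+C_0\Big(\sum_i\|g_i\|_4^2\Big)^2.$$

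*Proof.* Put $s_j=\sum_ig_i^j$. Pointwise, the sum of the products over distinct indices equals
$$s_1^4-6s_1^2s_2+3s_2^2+8s_1s_3-6s_4.$$
Since $|s_3|\le s_2^{3/2}$ and $s_4\le s_2^2$, Young's inequality shows that this is at least $\frac12s_1^4-\frac12C_0s_2^2$. Now average, and use $\|s_2\|_2\le\sum_i\|g_i\|_4^2$. ∎

By taking real and imaginary parts, it suffices to bound the fourth moment of $\sum_{\eta\in\mathcal A}g_\eta$, where
$$g_\eta(a)=\operatorname{Re}\big(\zeta_\eta W(a\eta/q)\big),\qquad|\zeta_\eta|=1.$$
Put $B(m)=|b_{|m|}|$. For $\boldsymbol\eta=(\eta_1,\dots,\eta_4)$, call $\mathbf m\in\mathbb Z^4$ a *solution* if $\prod_iB(m_i)\ne0$ and
$$m_1\eta_1+m_2\eta_2+m_3\eta_3+m_4\eta_4\equiv0\pmod q.\tag{6}$$
Every solution has $Y\le|m_i|\le Y^2$ and $(m_i,pP)=1$. By orthogonality,
$$\Big|\mathbb E_0\prod_ig_{\eta_i}\Big|\le J(\boldsymbol\eta):=\sum_{\text{solutions}}\ \prod_iB(m_i).$$

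**Step 1: a single $\eta$.** Decompose $g_\eta$ according to $M$. Four frequencies from four different scales $M$ cannot sum to zero, because the largest exceeds the sum of the other three in absolute value. Since $4Y^2<q$, they cannot sum to zero modulo $q$ either. Lemmas 10 and 12 give $\|g_\eta\|_4^2\ll y$.

**Step 2: a single cluster.** Let $\eta_1,\dots,\eta_4$ lie in a cluster $C$, and suppose that the four valuations $v_\ell(r_{\eta_i})$ are distinct for some $\ell\in S$. A solution would give $|\sum m_ir_{\eta_i}|_p\le q^{-1/2}$. This rational number has height $O(\log Z)=o(L)$, so it would be zero. That is impossible, because its four terms have distinct $\ell$-adic valuations. Hence $J(\boldsymbol\eta)=0$.

Now split any subset $C'\subset C$ into parts $C'_e$ according to the value $e=v_\ell(r_\eta)$. By Lemma 12,
$$\Big\|\sum_{\eta\in C'}g_\eta\Big\|_4^2\le C_0^{1/2}\sum_e\Big\|\sum_{\eta\in C'_e}g_\eta\Big\|_4^2.$$
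Apply this successively for each of the boundedly many primes of $S$. The final parts have at most two elements. So $g_C:=\sum_{\eta\in C}g_\eta$ satisfies $\|g_C\|_4^2\ll|C|\,y$.

Applying Lemma 12 to the functions $g_C$, we obtain
$$\Big\|\sum_{\eta\in\mathcal A}g_\eta\Big\|_4^4\ll p^2y^2+\sum_{\boldsymbol\eta}J(\boldsymbol\eta),\tag{7}$$
where $\eta_1,\dots,\eta_4$ run over elements of four different clusters.

**Step 3: four different clusters.** Fix such a quadruple $\boldsymbol\eta$, and let $U\subset\mathbb Q^4$ be the span of its solutions. We claim that $U$ projects injectively to every pair of coordinates.

Suppose this fails for the first two coordinates. Then there are two or three linearly independent solutions whose projections are linearly dependent. The projections satisfy a nontrivial relation with integer coefficients of size at most $2Y^4$. The corresponding combination of solutions is a nonzero vector $(0,0,w_3,w_4)$ satisfying (6), with $|w_i|\le6Y^6$. Both $w_3$ and $w_4$ are nonzero, since $6Y^6<q$. So $-w_4/w_3$ represents $\eta_3/\eta_4$ and has height at most $7y$. Thus $\eta_3$ and $\eta_4$ are adjacent, a contradiction. This proves the claim, and in particular $\dim U\le2$.

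If $\dim U\le1$, then any one coordinate determines a solution. By Cauchy–Schwarz,
$$J(\boldsymbol\eta)\le(\max B)^2\sum_mB(m)^2\ll Y^{-1/2}y\ll p^{-4}.$$

Suppose that $\dim U=2$. Let $\mathcal L$ be the lattice generated by the solutions, and let $\Delta_{ij}$ be the index in $\mathbb Z^2$ of its projection to the coordinates $i,j$. Put
$$B_{ij}=\sum_{\text{solutions}}B(m_i)^2B(m_j)^2.$$
By injectivity, $B_{ij}\ll y^2$. By Cauchy–Schwarz, $J(\boldsymbol\eta)^2\le B_{ij}B_{kl}$ whenever $\{i,j,k,l\}=\{1,2,3,4\}$. In particular
$$J(\boldsymbol\eta)\ll y^2.\tag{8}$$

Applying (F5) to $O(y^2)$ dyadic boxes gives
$$\sum_{\text{solutions}}\frac1{|m_im_j|}\ll y^2\big(\Delta_{ij}^{-1}+Y^{-1}\big).$$
The term $Y^{-1}$ accounts for the boxes whose points are collinear, since such a box contains $O(\min(M,M'))$ points with nonzero coordinates. We also have $\sum_m|m|B(m)^4\ll\sum_{m\le Y^2}\tau(m)^4/m\ll y^{16}$. Another application of Cauchy–Schwarz therefore gives
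$$B_{ij}\ll y^{17}\big(\Delta_{ij}^{-1}+Y^{-1}\big)^{1/2}.$$
So if some $\Delta_{ij}$ exceeds $p^{100}$, then again $J(\boldsymbol\eta)\ll p^{-4}$. The quadruples treated so far contribute $O(1)$ to (7).

It remains to count the quadruples with $\dim U=2$ and all $\Delta_{ij}\le p^{100}$. Let $\mathbf e,\mathbf e'$ be a basis of $\mathcal L$. The vector
$$e_4'\mathbf e-e_4\mathbf e'=(\pm\Delta_{14},\pm\Delta_{24},\pm\Delta_{34},0)$$
satisfies (6). Given $\eta_1$ and $\eta_2$, Lemma 7 with $\xi=\eta_2/\eta_1$ leaves $O(p^\varepsilon)$ choices for $\eta_3$. In the same way there are $O(p^\varepsilon)$ choices for $\eta_4$. So there are $O(p^{2+2\varepsilon})$ such quadruples, and by (8) they contribute $O(p^{2+2\varepsilon}y^2)$ to (7). ∎

## 7. The correlation: proof of Theorem 4(ii)

We first remove the Euler factors at $S$. Define real numbers $\kappa_d$, for $d\mid P^2$, by
$$\sum_d\kappa_dd^{-s}=\prod_{\ell\in S}\big(1-a_\ell\ell^{-1-s}+\mathbf 1_{\ell\nmid N}\,\ell^{-1-2s}\big).$$
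Then $\sum|\kappa_d|\le3^{|S|}\ll1$, and each $d$ is prime to $p$ and of size $q^{o(1)}$. Put
$$F^\flat(z)=\sum_d\kappa_dF(dz),\qquad\theta^\flat(a)=\sum_d\kappa_d\theta(da)=\sum_\eta\psi(\eta)F^\flat(a\eta/q).$$
On the upper half-plane, $F^\flat(z)=\sum_{(m,P)=1}c_me(mz)$.

**Lemma 13.** *If $1\le m\le Y^2$ and $(m,pP)=1$, then*
$$\mathbb E\,\theta^\flat(a)e(-ma/q)=c_m+O(pZ^{-1/3}).$$

*Proof.* The left side equals $\sum_\eta\psi(\eta)I(\eta^{-1}m)$, where $I(k)=\mathbb E\,F^\flat(a/q)e(-ka/q)$. Fix $\eta$, and put $k=\eta^{-1}m$ and $t=q^{-3/2}$. By (F4),
$$F^\flat\Big(\frac aq\Big)=F^\flat\Big(\frac aq+it\Big)-w\sum_d\kappa_dF\Big(\frac{(da)^*}q+\frac i{Nd\sqrt q}\Big).$$

Expand the last term in its Fourier series and average against $e(-ka/q)$. This produces Kloosterman sums with one argument equal to the unit $-k$. They are bounded by $\tau(q)\sqrt q$ [IK, Corollary 11.12]. So this term contributes
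$$\ll q^{-1/2+o(1)}\max_d\sum_{m'}|c_{m'}|e^{-2\pi m'/(Nd\sqrt q)}\ll q^{-1/4+o(1)}.$$

The first term contributes
$$\sum_{(m',P)=1}c_{m'}e^{-2\pi m't}\ \mathbb E\,e\big((m'-k)a/q\big).$$
The average vanishes unless $m'\equiv k\pmod{q/p}$. Among such $m'>Z$, the smallest contributes $O(Z^{-1/3})$. The others contribute
$$\ll q^{o(1)}\sum_{j\ge1}(jq/p)^{-1/2}e^{-\pi j/(p\sqrt q)}\ll q^{-1/4+o(1)}.$$

If $m'\le Z$ and $m'\equiv k\pmod{q/p}$, then $m'/m$ represents $\eta^{-1}$ and lies in $\mathcal R$. Both $m$ and $m'$ are positive and prime to $P$. Lemma 8 therefore gives $m'=m$, and so $\eta=1$. This one term equals $c_me^{-2\pi mt}=c_m+O(q^{-1})$. Summing over $\eta$ proves the lemma. ∎

We have $\theta^\flat(a\eta^{-1})=\psi(\eta)\theta^\flat(a)$. Hence, by Lemmas 13 and 10,
$$\mathbb E\,\theta^\flat\overline T=|\mathcal A|\ \mathbb E\,\theta^\flat(a)\overline{W(a/q)}=|\mathcal A|\Big(\sum_mb_mc_m+O(pY^2Z^{-1/3})\Big),$$
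and this has absolute value $\gg py$. Since $\sum|\kappa_d|\ll1$, there is a unit $d$ modulo $q$ with
$$\big|\mathbb E\,\theta(da)\overline{T(a)}\big|\gg py.\tag{9}$$
Moreover $\mathbb E\,T=0$, because the frequencies of $T$ are prime to $p$ and $n\ge2$.

Now let $c\in\mathbb C$, and let $\rho$ be the proportion of $a$ with $\theta(a)\ne c$. We may assume $\rho\le1/2$. Then $|c|^2\le2\,\mathbb E|\theta|^2$, so (3) gives $\mathbb E|\theta-c|^2\ll pL\log p$. Since $\mathbb E\,T=0$, we may replace $\theta$ by $\theta-c$ in (9). The function $\theta-c$ is supported on a set of density $\rho$. By Hölder's inequality and Proposition 11,
$$py\ll\big(\mathbb E|\theta-c|^2\big)^{1/2}\rho^{1/4}\big(\mathbb E|T|^4\big)^{1/4}\ll(pL\log p)^{1/2}\rho^{1/4}\big(p^{2+2\varepsilon}y^2\big)^{1/4}.$$
Therefore
$$\rho\gg\frac{p^{-2\varepsilon}(y/L)^2}{(\log p)^2}=\frac{p^{-6\varepsilon}}{(\log p)^2}\gg p^{-0.007}.$$
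This proves Theorem 4(ii), and with it Theorems 1 and 2. ∎

## References

[BBMM] V. Blomer, A. Burungale, P. Michel, J.-H. Min, *Generation of Hecke fields by squares of cyclotomic twists of modular L-values*, arXiv:2503.15040.

[BGHT] T. Barnet-Lamb, D. Geraghty, M. Harris, R. Taylor, *A family of Calabi–Yau varieties and potential automorphy II*, Publ. RIMS 47 (2011).

[BM] V. Blomer, P. Michel, *The unipotent mixing conjecture*, J. Anal. Math. 151 (2023).

[Ch] A. Chakravarthy, *The Iwasawa μ-invariants of elliptic curves over ℚ*, arXiv:2408.07826.

[CS] J. Coates, R. Sujatha, *Fine Selmer groups of elliptic curves over p-adic Lie extensions*, Math. Ann. 331 (2005).

[EPW] M. Emerton, R. Pollack, T. Weston, *Variation of Iwasawa invariants in Hida families*, Invent. Math. 163 (2006).

[GL] R. Gajek-Leonard, *A bound on the μ-invariants of supersingular elliptic curves*, arXiv:2409.18021.

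[Gr] R. Greenberg, *Iwasawa theory for elliptic curves*, Lecture Notes in Math. 1716 (1999).

[GV] R. Greenberg, V. Vatsal, *On the Iwasawa invariants of elliptic curves*, Invent. Math. 142 (2000).

[Ho] R. Holowinsky, *Sieving for mass equidistribution*, Ann. of Math. 172 (2010).

[HR] H. Halberstam, H.-E. Richert, *Sieve Methods*, Academic Press, 1974.

[IK] H. Iwaniec, E. Kowalski, *Analytic Number Theory*, AMS, 2004.

[Ka] K. Kato, *p-adic Hodge theory and values of zeta functions of modular forms*, Astérisque 295 (2004).

[Ko] S. Kobayashi, *Iwasawa theory for elliptic curves at supersingular primes*, Invent. Math. 152 (2003).

[KS] M. Kim, H.-S. Sun, *Modular symbols and modular L-values with cyclotomic twists*, preprint, 2017.

[Kw] J. Kwon, *Bianchi modular symbols and p-adic L-functions*, arXiv:2108.05592.

[LR] W. Luo, D. Ramakrishnan, *Determination of modular forms by twists of critical L-values*, Invent. Math. 130 (1997).

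[LY] Z. Lin, M. Yin, *On Greenberg's conjecture for rational elliptic curves at Eisenstein primes*, arXiv:2609.40282.

[MTT] B. Mazur, J. Tate, J. Teitelbaum, *On p-adic analogues of the conjectures of Birch and Swinnerton-Dyer*, Invent. Math. 84 (1986).

[Pi] G. Pisier, *An inequality for p-orthogonal sums in non-commutative $L_p$*, Illinois J. Math. 44 (2000).

[Po] R. Pollack, *On the p-adic L-function of a modular form at a supersingular prime*, Duke Math. J. 118 (2003).

[PR] R. Pollack, K. Rubin, *The main conjecture for CM elliptic curves at supersingular primes*, Ann. of Math. 159 (2004).

[Ru] K. Rubin, *The "main conjectures" of Iwasawa theory for imaginary quadratic fields*, Invent. Math. 103 (1991).

[Se] J.-P. Serre, *Propriétés galoisiennes des points d'ordre fini des courbes elliptiques*, Invent. Math. 15 (1972).
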